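\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sect}[1]{\vspace{3mm}\begin{center}\textbf{#1}\end{center}}

\begin{document}

\title{\bf Factorization and stability of pointwise multipliers,\\
and Kalton's $K$-space conjecture\\ for Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-14mm}

\begin{abstract}
\noindent {\footnotesize Let $E,F$ be Banach ideal spaces with the Fatou
property, and let $M(E,F)$ be the space of pointwise multipliers between them.
We determine all spaces $G$ for which $M(E,F)=G$ forces the Lozanovski\u{\i}
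factorization $F=E\odot G$. They are the spaces whose norm cannot be recovered
from sets of measure at most one, for any infinite measure. Every space of
finite cotype is of this kind. When $M(E,F)$ has finite cotype and full support,
we also prove that multipliers are stable: a map which commutes with
multiplications up to a bounded error is within a bounded error of a
multiplication. The proof rests on a gluing theorem for $p$-convex spaces.
The same theorem settles Kalton's $K$-space conjecture for Banach lattices:
a Banach lattice is a $K$-space if and only if its dual has finite cotype.}
\end{abstract}

\sect{1. Introduction and preliminaries}

The space $M(E,F)$ of pointwise multipliers plays the role of a quotient of
$F$ by $E$. It has now been computed for the main classes of spaces. Kolwicz,
Le\'snik and Maligranda \cite{KLM13} studied it for
Calder\'on--Lozanovski\u{\i} spaces and conjectured a formula. That formula was
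proved for Orlicz function spaces by Le\'snik and Tomaszewski \cite{LT17}, who
also treated Musielak--Orlicz spaces \cite{LT21}. The case of a symmetric base
space was settled by Kiwerski and Tomaszewski \cite{KT24}.

A formula for the quotient does not tell us whether the division is exact,
that is, whether
\begin{equation}\label{fact}
F=E\odot M(E,F),
\end{equation}
where $E\odot G=\{xg: x\in E,\ g\in G\}$. For $F=L^1$ this is the theorem of
Lozanovski\u{\i} \cite{Lo69}. It also holds if $E$ is $p$-convex and $F$ is
$p$-concave (Reisner \cite{Re81}, Schep \cite{Sc10}), and criteria for
particular classes are given in \cite{KLM14,LT17,KT24}. For Orlicz spaces,
\eqref{fact} is the relation
$\varphi^{-1}\approx\varphi_1^{-1}\varphi_2^{-1}$ between the three generating
functions, whose necessity was asked about in \cite[Problem 4, p.~77]{Ma89}.
It can fail \cite[Example 9]{KLM13}, but it holds when the function generating
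the multiplier space satisfies the $\Delta_2$-condition
\cite[proof of Theorem 8]{KLM13}.

We find the general form of this last fact, with no assumption of symmetry or
of a modular structure. We then ask whether an approximate multiplier must be
close to a true one. The answer also solves the three-space problem for local
convexity when the quotient is a Banach lattice.

\medskip
All spaces are real. Let $(\Omega,\Sigma,\mu)$ be a $\sigma$-finite measure
space and $L^0$ the space of classes of a.e.\ finite measurable functions.
A {\it Banach ideal space} is a Banach space $E\subset L^0$ such that
$x\in L^0$, $y\in E$ and $|x|\le|y|$ imply $x\in E$ and $\|x\|_E\le\|y\|_E$.
Its closed unit ball is $B_E$, and $B_E^+$ is the set of nonnegative elements
of $B_E$. Products of sets of functions are taken pointwise. We write
$\supp E=\Omega$ if $E$ contains an a.e.\ positive function. The {\it Fatou
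property} means that $0\le x_n\uparrow x$ and $x_n\in B_E$ imply $x\in B_E$.

{\it Unless stated otherwise, Banach ideal spaces are assumed to have support
$\Omega$ and the Fatou property.} We put
$$
M(E,F)=\{g\in L^0: gE\subset F\},\qquad
\|g\|_{M(E,F)}=\sup_{x\in B_E}\|gx\|_F ,
$$
and $E'=M(E,L^1)$. The condition $\supp M(E,F)=\Omega$ is not automatic, but
it is necessary for \eqref{fact}. Equality of spaces allows equivalent norms.

A Banach lattice $L$ is {\it $p$-convex}, respectively {\it $q$-concave}, with
constant $c\ge1$ if all finite sequences in $L$ satisfy
$$
\Big\|\big(\textstyle\sum|x_j|^p\big)^{1/p}\Big\|\le
c\big(\sum\|x_j\|^p\big)^{1/p},\quad\text{respectively}\quad
\big(\sum\|x_j\|^q\big)^{1/q}\le c\Big\|\big(\sum|x_j|^q\big)^{1/q}\Big\|.
$$
In the proofs, $p,q\in(1,\infty)$ are conjugate exponents. We use the following
known facts.

\begin{itemize}
\item[(P1)] Inclusions between Banach ideal spaces are continuous. The space
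$M(E,F)$ has the Fatou property, $\supp E'=\Omega$, and $E''=E$ with equal
norms \cite{KA82,KLM13}.

\item[(P2)] $B_{L^1}=B_EB_{E'}$. Without the Fatou property one still has
$B_{L^1}\subset(1+\varepsilon)B_EB_{E'}$ for every $\varepsilon>0$
\cite{Lo69,Gi81}.

\item[(P3)] The Calder\'on space $E^{1/2}G^{1/2}=\{y: y^2\in E\odot G\}$, with
the norm $\inf\{(\|x\|_E\|g\|_G)^{1/2}: y^2=xg\}$, is a Banach ideal space with
the Fatou property \cite{Lo69,Sc10}. Hence, by (P1), the equality of sets
$F=E\odot G$ implies $B_F\subset CB_EB_G$ for some $C\ge1$.

\item[(P4)] A Banach lattice $L$ has finite cotype if and only if it is
$q$-concave for some $q<\infty$. In that case it has an equivalent lattice norm
with $q$-concavity constant one. Otherwise, for each $n$ there are disjoint
$g_1,\dots,g_n\ge0$ in $L$ with $\|g_i\|\ge1$ and $\|\sum g_i\|\le2$. Moreover,
$L$ is $q$-concave if and only if $L^*$ is $p$-convex, and $L$ is $p$-convex if
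and only if $L^*$ is $q$-concave \cite[Sections 1.d, 1.f]{LT79}. In particular,
$G'$ is $p$-convex whenever the ideal space $G$ is $q$-concave.

\item[(P5)] (Bukhvalov--Lozanovski\u{\i}) Consider a family of bounded convex
subsets of $L^1$, each closed under convergence in measure on sets of finite
measure. If all its finite subfamilies have nonempty intersection, then so does
the whole family \cite{BL73}, \cite[Chapter X, \S5]{KA82}.
\end{itemize}

The results are arranged as follows. Section 2 deals with factorization.
Theorem 1 gives a necessary and sufficient condition for \eqref{fact}.
Theorem 2 characterizes, in terms of the norm of $G$ alone, the spaces $G$ for
which $M(E,F)=G$ always implies $F=E\odot G$. They include all spaces of finite
cotype, and Example 3 shows that there are others.

Section 3 contains the main tool, Theorem 3. Functions which almost agree on
the overlaps of order intervals in a $p$-convex space can be glued into a single
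function, with an error independent of the measure space.

Section 4 concerns approximate multipliers, which are the centralizers of
Kalton \cite{Ka88}. Cabello S\'anchez \cite{CS14} proved that centralizers
between Lebesgue spaces with different exponents are trivial. Theorem 4 proves
triviality for every pair whose multiplier space has finite cotype and full
support, and gives a converse.

Section 5 concerns $K$-spaces, that is, spaces on which every quasi-linear
functional is at finite distance from a linear one. The classical examples are
the spaces of nontrivial type (Kalton \cite{Ka78}) and the quotients of
$\mathcal L_\infty$-spaces (Kalton and Roberts \cite{KR83}), while $\ell^1$ is
not a $K$-space \cite{Ka78,Ri79}. Kalton conjectured that a Banach space is a
$K$-space exactly when its dual has finite cotype (see \cite{Ka03}). Theorem 5
proves this for all Banach lattices, and Corollary 3 extends it to their
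complemented subspaces. Nothing is claimed about general Banach spaces.

\sect{2. On the equality $F=E\odot M(E,F)$}

For $0\le w\in L^0$ write $w(A)=\int_Aw\,d\mu$. We call $w$ an {\it infinite
weight} if $w(\Omega)=\infty$. For such $w$ and every $N$ there is a set $S$
with $N\le w(S)<\infty$.

\begin{theorem}
Let $E,F$ be Banach ideal spaces such that $M=M(E,F)$ has support $\Omega$.
The following are equivalent:
\begin{itemize}
\item[$(i)$] $F\ne E\odot M$.
\item[$(ii)$] For every $\varepsilon>0$ there is an infinite weight $w$ such
that, for all $x\in B_E$ and $g\in B_M$, some set $A$ satisfies $w(A)\le1$ and
$\|gx\chi_{\Omega\setminus A}\|_F\le\varepsilon$.
\end{itemize}
\end{theorem}

\begin{proof}
Assume (i). Since $E\odot M\subset F$, there is $z\in B_F^+$ outside
$E\odot M$. Put $Y=E^{1/2}M^{1/2}$. Then $\sqrt z\notin Y=Y''$, so
$\int\sqrt z\,h\,d\mu=\infty$ for some $h\in B_{Y'}^+$. Take
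$w=\sqrt{\varepsilon z}\,h$. For $x\in B_E$ and $g\in B_M$ let
$A=\{|gx|>\varepsilon z\}$. Then
$$
w(A)\le\int\sqrt{|gx|}\,h\,d\mu\le1,\qquad
\|gx\chi_{\Omega\setminus A}\|_F\le\varepsilon\|z\|_F\le\varepsilon .
$$

Conversely, suppose that $F=E\odot M$, so that $B_F\subset CB_EB_M$. Given an
infinite weight $w$, choose $S$ with $2\le w(S)<\infty$. By (P2),
$w\chi_S/w(S)=zh$ with $z\in B_F^+$ and $h\in B_{F'}^+$. Write $z=Cgx$ with
$g\in B_M$ and $x\in B_E$. If $w(A)\le1$, then
$$
C\|gx\chi_{\Omega\setminus A}\|_F\ge\int_{\Omega\setminus A}zh\,d\mu\ge\frac12 .
$$
Thus (ii) fails for $\varepsilon<1/(2C)$.
\end{proof}

We need two cancellation rules. Rules of this kind are known
\cite{Sc10,KLM14}, and the proof below adapts Schep's argument.

\begin{lemma}
If $E,F,G$ are Banach ideal spaces and $F=E\odot G$, then $M(G,F)=E$ and
$G'=E\odot F'$.
\end{lemma}

\begin{proof}
Let $U,V$ be Banach ideal spaces and let $0\le z\in L^0$ satisfy
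\begin{equation}\label{canc}
zB_G\subset CB_UB_VB_G .
\end{equation}
We claim that $z\in U\odot V$. Put $Y=U^{1/2}V^{1/2}$ and take $h\in B_{Y'}^+$
such that $\lambda=\int\sqrt z\,h\,d\mu\in(0,\infty)$. By (P2),
$\sqrt z\,h=\lambda gg'$ with $g\in B_G^+$ and $g'\in B_{G'}^+$. By
\eqref{canc}, $zg=Cuvg_1$ with $u\in B_U^+$, $v\in B_V^+$ and $g_1\in B_G^+$.
Hence
$$
(\sqrt{uv}\,h)^2\,g_1g'=C^{-1}\lambda^2(gg')^3 .
$$
Take cube roots and integrate. Since $\int gg'\,d\mu=1$, H\"older's inequality
gives $\lambda^2\le C$. By truncation of $h$, we get
$\int\sqrt z\,h\,d\mu\le\sqrt C$ for every $h\in B_{Y'}^+$. Thus
$\sqrt z\in Y''=Y$, as claimed.

Every $0\le z\in M(G,F)$ satisfies \eqref{canc}, for some $C$, with $U=E$ and
$V=L^\infty$. Every $z\in B_{G'}^+$ satisfies it with $U=E$ and $V=F'$, because
$zB_G\subset B_{L^1}=B_FB_{F'}$. So $M(G,F)\subset E$ and
$G'\subset E\odot F'$. The reverse inclusions follow from $E\odot G\subset F$.
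\end{proof}

Let us call a Banach ideal space $G$ {\it localized} if there are an infinite
weight $w$ and a constant $C$ such that
\begin{equation}\label{loc}
\|g\|_G\le C\sup\{\|g\chi_A\|_G: w(A)\le1\}\qquad\text{for all }g\in G .
\end{equation}
This property is unchanged by passing to an equivalent lattice norm.

\begin{theorem}
For a Banach ideal space $G$ the following are equivalent:
\begin{itemize}
\item[$(i)$] $G$ is not localized.
\item[$(ii)$] For all Banach ideal spaces $E,F$ with $M(E,F)=G$ we have
$F=E\odot G$.
\item[$(iii)$] For all Banach ideal spaces $E,F$ with $M(E,F)=G$ we have
$E=M(G,F)$, that is, $E$ is $F$-perfect up to equivalence of norms.
\end{itemize}
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii). Suppose that $M=M(E,F)=G$ and $F\ne E\odot M$. Take $w$
from Theorem 1 with $\varepsilon=1/4$. If $\|g\|_M=1$, choose $x\in B_E$ with
$\|gx\|_F\ge3/4$. The corresponding set $A$ satisfies $w(A)\le1$ and
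$\|g\chi_A\|_M\ge\|gx\chi_A\|_F\ge1/2$. Hence $G$ is localized.

(ii)$\Rightarrow$(iii). This is Lemma 1.

(iii)$\Rightarrow$(i). Assume \eqref{loc}. Since $\sqrt w\notin L^2$, there is
$v\in B_{L^2}^+$ with $\int v\sqrt w\,d\mu=\infty$. By (P2), $v^2=g_0u_0$ with
$g_0\in B_G^+$ and $u_0\in B_{G'}^+$. Define $E$ by the norm
$$
\|x\|_E=\max\Big(\|x^2\|_{G'}^{1/2},\ \int|x|\sqrt{wg_0}\,d\mu\Big),
$$
and let $F=E'$. Both spaces have the Fatou property and support $\Omega$. The
norm of $M=M(E,F)$ is
$$
\|g\|_M=\sup_{x,y\in B_E}\int|gxy|\,d\mu .
$$
For $x,y\in B_E$ we have $|xy|\le(x^2+y^2)/2\in B_{G'}$, so $G\subset M$.

If $w(A)\le1$ and $u\in B_{G'}^+$, then
$$
\int_A\sqrt{uwg_0}\,d\mu\le\Big(\int ug_0\,d\mu\Big)^{1/2}w(A)^{1/2}\le1 .
$$
Thus $\sqrt u\,\chi_A\in B_E$, and $\int_A|g|u\,d\mu\le\|g\|_M$. Taking the
supremum over $u$ and $A$ and using \eqref{loc}, we get $\|g\|_G\le C\|g\|_M$
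for $g\in G$. Every nonnegative element of $M$ is an increasing limit of
elements of $G$, so the Fatou property gives $M=G$.

Finally, $\int\sqrt{u_0wg_0}\,d\mu=\infty$, so $\sqrt{u_0}\notin E$. On the
other hand, $\sqrt{u_0}\,x\in G'$ for every $x\in E$. Therefore
$\sqrt{u_0}\,g\in E'$ for every $g\in G$, that is, $\sqrt{u_0}\in M(G,F)$.
So (iii) fails.
\end{proof}

\begin{corollary}
If $M(E,F)$ has finite cotype and support $\Omega$, then
$$
F=E\odot M(E,F),\qquad E=M(M(E,F),F),\qquad M(E,F)'=E\odot F'.
$$
\end{corollary}

\begin{proof}
By Theorem 2 and Lemma 1 it suffices to show that a space $G$ of finite cotype
is not localized. Renorm $G$ so that its $q$-concavity constant is one; the
Fatou property of the new norm will not be needed. Let $w$ be an infinite weight
and $1<N\le w(S)<\infty$. By (P2), $w\chi_S/w(S)=gh$ with $g,h\ge0$,
$\|g\|_G=1$ and $\|h\|_{G'}\le1+1/N$. If $w(A)\le1$, then
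$\int_{\Omega\setminus A}gh\,d\mu\ge1-1/N$, and so
$$
\|g\chi_A\|_G^q\le1-\|g\chi_{\Omega\setminus A}\|_G^q
\le1-\Big(\frac{N-1}{N+1}\Big)^q .
$$
For large $N$ this contradicts \eqref{loc}.
\end{proof}

\begin{remark}
The closest predecessor of Corollary 1 is Kalton's work on Banach envelopes
\cite{Ka86}. He showed, in particular for quasi-Banach spaces with an
unconditional basis, that finite cotype of the dual forces local convexity.
Since $M(E,F)=(E\odot F')'$, the last equality in Corollary 1 is an instance of
the same principle. Theorem 2 gives its exact range of validity for products of
ideal spaces.
\end{remark}

\begin{example}
Let $\psi$ be a finite-valued Orlicz function. Then {\it the equality
$M(E,F)=L^\psi[0,1]$ implies $F=E\odot L^\psi[0,1]$ for all $E,F$ if and only
if $\psi$ satisfies the $\Delta_2$-condition for large arguments.}

Under that condition $L^\psi$ has finite cotype (see \cite{KMP03}). If it
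fails, there is $b\ge0$ with $\int\psi(b)\le1$ and $\int\psi(2b)=\infty$. Put
$w=\psi(2b)$. If $g$ has Luxemburg norm one and $B=\{|g|>b/2\}$, then
$\|g\chi_B\|\ge1/2$. Either $w(B)\le1$, or $B$ has a subset $A$ with $w(A)=1$.
In the second case $\int_A\psi(4|g|)\ge1$, so $\|g\chi_A\|\ge1/4$. Thus
\eqref{loc} holds with $C=4$.
\end{example}

\begin{example}
The spaces $L^\infty[0,1]$ and $L^{r,\infty}[0,1]$, $1<r<\infty$, are localized
by $w(t)=1/t$. Indeed, a set $B$ of measure $2s>0$ has a subset
$A\subset[s,1]$ of measure $s$, and then $w(A)\le1$. Apply this to the level
sets of $|g|$.
\end{example}

\begin{example}
{\it There is a space which contains $\ell^\infty$ and is not localized.} So
condition (i) of Theorem 2 is strictly weaker than finite cotype.

Let $\Omega=\mathbb N\times\{0,1\}^{\mathbb N}$ carry the product of the
counting and the coin-tossing measures. Consider the rational-valued
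probability densities which vanish for all but finitely many $i\in\mathbb N$
and depend on finitely many binary coordinates. Let $(\rho_k,\delta_k)_{k\ge1}$
list all pairs consisting of such a density and a number $2^{-m}$, $m\ge1$.

Choose $n_0<n_1<\cdots$ so that $\rho_k$ involves only the first $n_{k-1}$
binary coordinates and $2^{n_{k-1}-n_k}\le\delta_k$. Let $H_k$ be the product of
$\mathbb N$ with an event of probability $\delta_k$ determined by the
coordinates in $(n_{k-1},n_k]$. Denote by $\E_k$ the average over the
coordinates after $n_k$.

We define lattice norms satisfying $\|g\|_k=\|\E_k|g|\,\|_k$, starting with
$\|g\|_0=\sup_i\|g(i,\cdot)\|_{L^1}$. Given $\|\cdot\|_{k-1}$, apply (P2) in the
finite-dimensional space of $\E_{k-1}$-invariant functions carried by
$\supp\rho_k$. We get $g_k,h_k\ge0$ in that space such that $\rho_k=g_kh_k$,
$\|g_k\|_{k-1}\le1$ and $\int|g|h_k\,d\mu\le\|g\|_{k-1}$ for all $g$. Put
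$$
\|g\|_k=\max\Big(\|g\|_{k-1},\ \delta_k^{-1/2}\int_{H_k}|g|h_k\,d\mu\Big),
\qquad \|g\|_G=\sup_k\|g\|_k .
$$
The space $G$ has the Fatou property. The conditional Cauchy--Schwarz
inequality gives $\|g\|_k\le\|(\E_{k-1}g^2)^{1/2}\|_{k-1}$. By iteration,
\begin{equation}\label{iter}
\|g\|_G\le\|(\E_kg^2)^{1/2}\|_k\qquad(k\ge0).
\end{equation}
The case $k=0$ shows that $\chi_\Omega\in G$ and that the bounded functions of
$i$ alone form an isometric copy of $\ell^\infty$.

Let $w$ be an infinite weight and $\delta=2^{-m}$. Choose $S$ with
$2\delta^{-3}\le w(S)<\infty$, and then $k$ with $\delta_k=\delta$ and
$\|\rho_k-w\chi_S/w(S)\|_{L^1}\le\delta^3/2$. The function $g=g_k\chi_{H_k}$
satisfies $\|g\|_G\ge\delta^{1/2}$ and $\|g\|_{k-1}\le\delta$. If $w(A)\le1$,
then $\int_A\rho_k\,d\mu\le\delta^3$. With $a=\E_k\chi_A$, inequality
\eqref{iter} gives
$$
\|g\chi_A\|_G\le\|g\sqrt a\|_k\le
\max\Big(\delta,\ \delta^{-1/2}\Big(\int a\rho_k\,d\mu\Big)^{1/2}\Big)
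=\delta\le\delta^{1/2}\|g\|_G .
$$
Since $\delta$ is arbitrarily small, \eqref{loc} fails.
\end{example}

\sect{3. On the construction of a multiplier from local data}

Think of $\omega_u$ below as a multiplier which is known, up to a bounded
error, on the order interval $[-u,u]$. We look for one function that serves on
all these intervals at once.

\begin{theorem}
Let $X$ be a Banach ideal space which is $p$-convex with constant $c$, where
$1<p<\infty$, and let $q=p/(p-1)$. Suppose that $\delta>0$ and that functions
$\omega_u\in L^0$, $u\in B_X^+$, satisfy
\begin{equation}\label{comp}
\int\min(u,v)\,|\omega_u-\omega_v|\,d\mu\le\delta
\qquad\text{for all }u,v\in B_X^+ .
\end{equation}
Then there is $\omega\in L^0$ such that
$$
\int u\,|\omega_u-\omega|\,d\mu\le26\,c\,q^2\delta
\qquad\text{for all }u\in B_X^+ .
$$
\end{theorem}

\begin{proof}
We may assume $\delta=1$. Let $\mathcal B$ be the set of all $u\ge0$ such that
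$(cu)^p$ is dominated by a finite convex combination of functions $v^p$ with
$v\in B_X^+$. Then
$$
c^{-1}B_X^+\subset\mathcal B\subset B_X^+ .
$$
Moreover, $\mathcal B$ contains every $u\ge0$ such that $u^p$ is dominated by a
finite convex combination of $p$-th powers of elements of $\mathcal B$.

\smallskip
$1^0$. {\it An estimate in the mean.} Fix $v\in\mathcal B$ and $R\ge1$. Let
$\mathcal C$ be the class of random functions $U$ which take finitely many
values, all in $\mathcal B$, and satisfy
$$
U\le Rv,\qquad \E\,U^p\le v^p\qquad\text{a.e.\ on }\Omega .
$$
Put
$$
e(U)=\E\int U\,|\omega_U-\omega_v|\,d\mu,\qquad D=\sup_{U\in\mathcal C}e(U).
$$
Since $U\le R\min(U,v)$, condition \eqref{comp} gives $D\le R<\infty$. We claim
that
\begin{equation}\label{mean}
D\le24q^2,
\end{equation}
whatever the value of $R$.

Let $U_1,U_2$ be independent copies of $U\in\mathcal C$, and put
$$
W=2^{-1/p}\max(U_1,U_2).
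$$
Then $W^p\le(U_1^p+U_2^p)/2$ and $W\le Rv$, so $W\in\mathcal C$. Also
$U_i\le2\min(U_i,W)$, and hence
\begin{equation}\label{two}
\int U_i\,|\omega_{U_i}-\omega_W|\,d\mu\le2\qquad(i=1,2).
\end{equation}
Let $\lambda=4q$ and consider the random subsets of $\Omega$
$$
A_1=\{U_1>\lambda v,\ U_2\le\lambda v\},\qquad
A_2=\{U_2>\lambda v,\ U_1\le\lambda v\}.
$$
They are disjoint, and $2^{1/p}W=U_i$ on $A_i$. By \eqref{two},
\begin{equation}\label{split}
2^{1/p}\int W\,|\omega_W-\omega_v|\,d\mu\ge
\sum_{i=1}^2\int_{A_i}U_i\,|\omega_{U_i}-\omega_v|\,d\mu-4 .
\end{equation}

For almost every $t\in\Omega$, the event $U_2(t)>\lambda v(t)$ has probability
at most $\lambda^{-p}\le1/\lambda$. This is Markov's inequality if $v(t)>0$,
and the event is empty if $v(t)=0$. The integrand over $A_1$ depends only on
$U_1$, so independence gives
\begin{align*}
\E\int_{A_1}U_1|\omega_{U_1}-\omega_v|\,d\mu
&\ge\Big(1-\frac1\lambda\Big)\,
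\E\int_{\{U_1>\lambda v\}}U_1|\omega_{U_1}-\omega_v|\,d\mu\\
&\ge\Big(1-\frac1\lambda\Big)e(U)-\lambda .
\end{align*}
In the last step we used \eqref{comp} and the fact that
$U_1\le\lambda\min(U_1,v)$ on $\{U_1\le\lambda v\}$. The same estimate holds
for $A_2$.

Take expectations in \eqref{split}, divide by $2$, use $e(W)\le D$, and take
the supremum over $U$. We obtain
$$
2^{-1/q}D\ge\Big(1-\frac1{4q}\Big)D-4q-2 .
$$
By convexity $2^{-1/q}\le1-1/(2q)$. As $D$ is finite, it follows that
$D\le4q(4q+2)\le24q^2$. This proves \eqref{mean}.

\smallskip
$2^0$. {\it Finitely many intervals.} For $u\in\mathcal B$ define the convex
functional
$$
\Psi_u(\omega)=\int u\,|\omega_u-\omega|\,d\mu\in[0,\infty],\qquad\omega\in L^0 .
$$
Fix $u_1,\dots,u_n\in\mathcal B$. Given $\alpha_j>0$ with $\sum\alpha_j=1$, put
$v=(\sum\alpha_ju_j^p)^{1/p}\in\mathcal B$, and let $U=u_j$ with probability
$\alpha_j$. Then $U\in\mathcal C$ for $R=\max_j\alpha_j^{-1/p}$. By \eqref{mean},
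\begin{equation}\label{avg}
\sum_j\alpha_j\Psi_{u_j}(\omega_v)\le24q^2 .
\end{equation}
Let $\Gamma$ be the set of $s\in\mathbb R^n$ for which some $\omega\in L^0$
satisfies $\Psi_{u_j}(\omega)\le s_j$ for all $j$. It is a convex subset of
$[0,\infty)^n$, and it is nonempty by \eqref{avg}.

Suppose that $\Gamma$ misses the open convex set $\{s:\max_js_j<25q^2\}$. By
separation there is a probability vector $\beta$ with
$\sum\beta_js_j\ge25q^2$ on $\Gamma$. For small $\theta>0$ the positive weights
$\alpha_j=(1-\theta)\beta_j+\theta/n$ then satisfy $\sum\alpha_js_j>24q^2$ on
$\Gamma$, contrary to \eqref{avg}. Hence some $\omega$ satisfies
$\Psi_{u_j}(\omega)\le25q^2$ for all $j$.

\smallskip
$3^0$. {\it All intervals.} The sets $C_u=\{\omega:\Psi_u(\omega)\le25q^2\}$,
$u\in\mathcal B$, are convex. They are closed in measure by Fatou's lemma, and
every finite subfamily has a common point by $2^0$. Fix an a.e.\ positive
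$u_0\in\mathcal B$. The sets $(C_u\cap C_{u_0})-\omega_{u_0}$ are bounded in
$L^1(u_0\,d\mu)$, so (P5) gives a function $\omega$ lying in every $C_u$.

Finally, if $u\in B_X^+$, then $u/c\in\mathcal B$ and
$$
\int u\,|\omega_u-\omega|\,d\mu\le
c\int\frac uc\,|\omega_u-\omega_{u/c}|\,d\mu+c\,\Psi_{u/c}(\omega)
\le c\,(1+25q^2)\le26\,c\,q^2 .\qedhere
$$
\end{proof}

\begin{remark}
Gaining a fixed factor by doubling the number of vectors is the idea behind
Kalton's proof for spaces of nontrivial type \cite{Ka78}. There the gain comes
from cancellation in sums, which is unavailable here because $X$ may contain
$\ell^\infty$. In $1^0$ it comes instead from the fact that the large values of
two independent copies rarely occur at the same point.
\end{remark}

\sect{4. On the stability of pointwise multipliers}

A map $T:E\to L^0$ is a {\it centralizer from $E$ to $F$} if $T(sx)=sT(x)$ for
all scalars $s$ and there is $\delta>0$ such that
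\begin{equation}\label{cent}
\|T(ax)-aT(x)\|_F\le\delta\,\|a\|_{L^\infty}\|x\|_E
\qquad(a\in L^\infty,\ x\in E).
\end{equation}
Neither additivity nor continuity is assumed. Such maps arise in interpolation
theory and describe extensions of $L^\infty$-modules \cite{Ka88,CS14}.

We call $T$ {\it trivial} if there are $\omega\in L^0$ and a constant $C$ with
$\|T(x)-\omega x\|_F\le C\|x\|_E$ for all $x\in E$. If in addition $T$ takes its
values in $F$, then $\omega\in M(E,F)$.

\begin{theorem}
Let $E,F$ be Banach ideal spaces such that $M=M(E,F)$ has support $\Omega$.
\begin{itemize}
\item[$(i)$] If $M$ has finite cotype, then every centralizer from $E$ to $F$
is trivial. More precisely, there is $K=K(E,F)$ such that \eqref{cent} implies
$$
\|T(x)-\omega x\|_F\le K\delta\|x\|_E\qquad(x\in E)
$$
for some $\omega\in L^0$.
\item[$(ii)$] Suppose that $F$ has finite cotype. Then $M$ has finite cotype if
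and only if $F=E\odot M$ and every centralizer from $E$ to $F$ is trivial.
\end{itemize}
\end{theorem}

\begin{proof}
Put $X=M'$. If $F=E\odot M$, then Lemma 1 and (P3) give $C\ge1$ with
\begin{equation}\label{balls}
B_E^+B_{F'}^+\subset B_X^+\subset CB_E^+B_{F'}^+ .
\end{equation}

(i) By Corollary 1, \eqref{balls} holds. By (P4), $X$ is $p$-convex for some
$p>1$. For $x\in B_E^+$ put $\tau_x=T(x)/x$ on $\supp x$ and $\tau_x=0$
elsewhere. If $|y|\le x$, apply \eqref{cent} with $a=y/x$ on $\supp x$ and
$a=0$ elsewhere. This gives
\begin{equation}\label{local}
\|T(y)-\tau_xy\|_F\le\delta .
\end{equation}
Consequently $\|\min(x,x')(\tau_x-\tau_{x'})\|_F\le2\delta$ for
$x,x'\in B_E^+$. For $h,h'\in B_{F'}^+$ we have
$\min(xh,x'h')\le\min(x,x')(h+h')$, and so
\begin{equation}\label{four}
\int\min(xh,x'h')\,|\tau_x-\tau_{x'}|\,d\mu\le4\delta .
\end{equation}

For each $u\in B_X^+$ fix a factorization $u=Cx_uh_u$ as in \eqref{balls}, and
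put $\omega_u=\tau_{x_u}$. By \eqref{four}, these functions satisfy
\eqref{comp} with $4C\delta$ in place of $\delta$. Theorem 3 gives
$\omega\in L^0$ such that $\int u|\omega_u-\omega|\,d\mu\le K_1\delta$ for all
$u\in B_X^+$, where $K_1$ depends only on $E$ and $F$.

Let $y\in B_E$ and $h\in B_{F'}^+$, and put $x=|y|$, $u=xh$. Then
$u=C\min(xh,x_uh_u)$, so \eqref{four} yields
$$
\int xh\,|\tau_x-\omega|\,d\mu\le
\int u\,|\tau_x-\omega_u|\,d\mu+K_1\delta\le(4C+K_1)\delta .
$$
Take the supremum over $h$ and use $F=F''$ and \eqref{local}. We get
$\|T(y)-\omega y\|_F\le(1+4C+K_1)\delta$. Homogeneity finishes the proof of (i).

\smallskip
(ii) Necessity follows from Corollary 1 and (i). For sufficiency, assume that
$F=E\odot M$ and that $M$ does not have finite cotype. We construct a nontrivial
centralizer, starting from a logarithmic formula of Kalton--Peck type
\cite{KP79}.

\smallskip
$1^0$. {\it Local data on $X$.} For $k\ge1$ let $n_k=2^{4^k}$. By (P4), choose
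disjoint $g_{k,1},\dots,g_{k,n_k}\ge0$ with $\|g_{k,i}\|_M\ge1$ and
$\|\sum_ig_{k,i}\|_M\le2$. For $j=(k,i)$ and $u\in B_X^+$ put
$$
f_j=2^{-k}g_{k,i},\qquad a_j(u)=\int uf_j\,d\mu .
$$
Then $\sum_ja_j(u)\le2$. If $a_j(u)=0$, then $f_j=0$ a.e.\ on $\supp u$, and
such terms are omitted from the sums below. Since
$\min(s,t)|\log(s/t)|\le|s-t|$ for $s,t>0$, we have
\begin{equation}\label{log}
\int\min(u,v)\sum_jf_j\Big|\log\frac{a_j(u)}{a_j(v)}\Big|\,d\mu
\le\sum_j|a_j(u)-a_j(v)|\le4 .
\end{equation}
Fix an a.e.\ positive $u_0\in B_X^+$. Define
$$
\omega_u=\sum_jf_j\log\frac{a_j(u)}{a_j(u_0)}\quad\text{on }\supp u,
\qquad\omega_u=0\quad\text{elsewhere}.
$$
By \eqref{log} with $v=u_0$, the series converges absolutely a.e.\ on
$\supp u$. By \eqref{log} again, \eqref{comp} holds with $\delta=4$.

\smallskip
$2^0$. {\it The centralizer.} The space $F'$ is $p$-convex for some $p>1$. For
fixed $x\in B_E^+$, apply Theorem 3 in $F'$ to the functions $x\omega_{xh}$,
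$h\in B_{F'}^+$. We obtain $S(x)\in L^0$ such that
\begin{equation}\label{S}
\int h\,|x\omega_{xh}-S(x)|\,d\mu\le K_2\qquad(h\in B_{F'}^+),
\end{equation}
with $K_2$ independent of $x$. Put $T(0)=0$ and
$$
T(x)=\|x\|_E\,\sgn(x)\,S(|x|/\|x\|_E)\qquad(x\ne0).
$$
This map is homogeneous, so it suffices to check \eqref{cent} when
$\|a\|_{L^\infty}=\|x\|_E=1$. If $ax=0$, then $T(ax)=aT(x)=0$. Otherwise let
$r=\|ax\|_E\le1$ and $y=|ax|/r$. Then
$|T(ax)-aT(x)|\le\big|rS(y)-|a|S(|x|)\big|$. For $h\in B_{F'}^+$ we have
$|ax|h\le\min(yh,|x|h)$, so \eqref{S} gives
$$
\int h\,|T(ax)-aT(x)|\,d\mu\le
2K_2+\int|ax|h\,|\omega_{yh}-\omega_{|x|h}|\,d\mu\le2K_2+4 .
$$
Thus $T$ is a centralizer from $E$ to $F$.

\smallskip
$3^0$. {\it Nontriviality.} Suppose that $T$ is trivial, with a function
$\omega$. By \eqref{balls}, each nonzero $u\in C^{-1}B_X^+$ equals $xh$ with
$x\ge0$, $\|x\|_E=1$ and $h\in B_{F'}^+$. Hence \eqref{S} gives a constant
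$K_3$ with
$$
\int u\,|\omega_u-\omega|\,d\mu\le K_3\qquad(u\in C^{-1}B_X^+).
$$
Fix $k$ and put $n=n_k$. Choose $u_i\in C^{-1}B_X^+$ carried by
$\supp g_{k,i}$ with $\int u_ig_{k,i}\,d\mu\ge1/(2C)$, and let
$\bar u=n^{-1}\sum_{i=1}^nu_i$. Then $\bar u\in C^{-1}B_X^+$, and so
$$
J:=\frac1n\sum_{i=1}^n\int u_i(\omega_{u_i}-\omega_{\bar u})\,d\mu\le2K_3 .
$$
Since $u_i\le n\min(u_i,\bar u)$, estimate \eqref{log} permits termwise
integration:
$$
J=\sum_j\ \frac1n\sum_{i=1}^na_j(u_i)\log\frac{a_j(u_i)}{a_j(\bar u)} .
$$
The contribution of every $j$ is nonnegative, by convexity of $t\log t$. For
$j=(k,i)$, disjointness shows that it equals $n^{-1}a_j(u_i)\log n$. Therefore
$$
2K_3\ge J\ge\frac{2^{-k}\log n_k}{2C}=\frac{2^k\log2}{2C},
$$
which is false for large $k$.
\end{proof}

The assumption on $F$ in (ii) cannot be omitted. For $E=L^\infty$ we have
$M=F$, and every centralizer is trivial with $\omega=T(\chi_\Omega)$. Still,
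there is an exact counterpart of Theorem 2.

\begin{corollary}
A Banach ideal space $G$ has finite cotype if and only if, for all Banach ideal
spaces $E,F$ with $M(E,F)=G$, every centralizer from $E$ to $F$ is trivial.
\end{corollary}

\begin{proof}
Use Theorem 4(i) in one direction. In the other, use Theorem 4(ii) with $E=G'$
and $F=L^1$, for which $M(E,F)=G$ and $F=E\odot G$ by (P1) and (P2).
\end{proof}

\sect{5. On Banach lattices which are $K$-spaces}

A real function $f$ on a Banach space $Y$ is {\it quasi-linear} with constant
$\delta$ if $f(sx)=sf(x)$ for all scalars $s$ and
$$
|f(x+y)-f(x)-f(y)|\le\delta(\|x\|+\|y\|)\qquad(x,y\in Y).
$$
The space $Y$ is a {\it $K$-space} if for every such $f$ there is a linear
functional $\ell$, not necessarily continuous, with
$\sup_{x\in B_Y}|f(x)-\ell(x)|<\infty$. Equivalently \cite{Ka78}, a
quasi-Banach space $Z$ is locally convex whenever it has a closed locally convex
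subspace $Z_0$ with $Z/Z_0$ isomorphic to $Y$.

We use the theorem of Kalton and Roberts \cite{KR83} in the following form.
{\it There is an absolute constant $\kappa$ such that, for every $n$ and every
quasi-linear $f$ on $\ell^\infty_n$ with constant one, some linear $\ell$
satisfies $|f(a)-\ell(a)|\le\kappa\|a\|_\infty$ for all $a$.} This linearizes
$f$ on each order interval of a lattice, and Theorem 3 joins the pieces.

\begin{theorem}
For a Banach lattice $L$ the following are equivalent:
\begin{itemize}
\item[$(i)$] $L$ is a $K$-space.
\item[$(ii)$] $L^*$ has finite cotype.
\item[$(iii)$] $L$ is $p$-convex for some $p>1$.
\end{itemize}
If $L$ is $p$-convex with constant $c$, where $1<p<\infty$ and $q=p/(p-1)$,
then for every quasi-linear $f$ on $L$ with constant one there is a linear
$\ell$ such that
\begin{equation}\label{K}
|f(x)-\ell(x)|\le(53\,\kappa\,c\,q^2+2)\|x\|\qquad(x\in L).
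\end{equation}
\end{theorem}

\begin{proof}
Conditions (ii) and (iii) are equivalent by (P4).

The implication (i)$\Rightarrow$(ii) is the known half, valid for every Banach
space. In a $K$-space the distance to the linear functionals is bounded
uniformly over all quasi-linear $f$ with constant one \cite{Ka78}, and such a
bound passes to uniformly complemented subspaces. If the dual has no finite
cotype, the space contains uniformly complemented copies of $\ell^1_n$, by the
Maurey--Pisier theorem and duality. Ribe's functional \cite{Ri79} shows that the
bounds for $\ell^1_n$ tend to infinity.

It remains to prove \eqref{K}.

\smallskip
$1^0$. {\it Finite dimension.} Let $L$ be $\mathbb R^n$ with a lattice norm,
viewed as an ideal space over the counting measure. For $u\in B_L^+$, the
function $a\mapsto f(au)$ is quasi-linear with constant one on
$\ell^\infty(\supp u)$. The Kalton--Roberts theorem gives
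$\omega_u\in\mathbb R^n$ such that
\begin{equation}\label{KR}
|f(y)-\langle\omega_u,y\rangle|\le\kappa\qquad\text{whenever }|y|\le u .
\end{equation}
Apply this, for both $u$ and $v$, to $y=\min(u,v)\sgn(\omega_u-\omega_v)$. We
obtain
$$
\langle\min(u,v),|\omega_u-\omega_v|\rangle\le2\kappa .
$$
By Theorem 3 there is $\omega\in\mathbb R^n$ with
$\langle u,|\omega_u-\omega|\rangle\le52\kappa cq^2$ for all $u\in B_L^+$.
Using \eqref{KR} with $u=|y|$ for $y\in B_L$, and then homogeneity, we get
\begin{equation}\label{fin}
|f(y)-\langle\omega,y\rangle|\le53\,\kappa\,c\,q^2\|y\|\qquad(y\in L).
\end{equation}

\smallskip
$2^0$. {\it A finite-dimensional subspace of a general lattice.} Let
$V\subset L$ have a basis $v_1,\dots,v_d$, and put $e=\sum|v_k|$. By Kakutani's
theorem, the ideal generated by $e$ can be identified as a vector lattice with
a space $C(Q)$, $Q$ compact, so that $e$ is the constant function $1$. The
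expressions $(\sum|x_j|^p)^{1/p}$ are then computed pointwise
\cite[Section 1.d]{LT79}.

Let $\varepsilon>0$. The ball $B_V$ is equicontinuous. So there are a partition
of unity $\phi_1,\dots,\phi_n$ on $Q$, with no $\phi_j$ identically zero, and
points $t_j\in Q$ such that
$$
|v(t)-v(t_j)|\le\varepsilon\|v\|_L/\|e\|_L\qquad(v\in V,\ \phi_j(t)>0).
$$
Let $X$ be $\mathbb R^n$ with the lattice norm
$$
\|a\|_X=\Big\|\Big(\sum_j|a_j|^p\phi_j\Big)^{1/p}\Big\|_L .
$$
It is $p$-convex with constant $c$, because $L$ is. Define $P:V\to X$ and
$I:X\to L$ by $Pv=(v(t_j))_j$ and $Ia=\sum_ja_j\phi_j$. Jensen's inequality and
the choice of the $\phi_j$ give
$$
\|I\|\le1,\qquad\|P\|\le1+\varepsilon,\qquad
\|v-IPv\|_L\le\varepsilon\|v\|_L .
$$
Put $r(v)=f(v-IPv)$. By quasi-linearity,
$$
|f(v)-f(IPv)-r(v)|\le(1+2\varepsilon)\|v\|_L .
$$

The function $f\circ I$ is quasi-linear on $X$ with constant one. By
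\eqref{fin}, $f(IPv)$ differs from a linear function of $v$ by at most
$53\kappa cq^2(1+\varepsilon)\|v\|_L$. The function $r$ is quasi-linear on $V$
with constant $\varepsilon$. So for $v=\sum s_kv_k$,
$$
\Big|r(v)-\sum_ks_kr(v_k)\Big|\le\varepsilon d\sum_k|s_k|\,\|v_k\|_L
\le\varepsilon C_V\|v\|_L ,
$$
where $C_V$ does not depend on $\varepsilon$. For small $\varepsilon$, the three
estimates give a linear functional $\ell_V$ on $V$ which satisfies \eqref{K}
there.

\smallskip
$3^0$. {\it The whole lattice.} Take an ultrafilter refining the order filter
on the directed set of finite-dimensional subspaces of $L$. For fixed $x$, the
numbers $\ell_V(x)$ with $x\in V$ are bounded, by \eqref{K}. Their limit
$\ell(x)$ along the ultrafilter is linear in $x$ and satisfies \eqref{K}.
\end{proof}

\begin{corollary}
A complemented subspace $Y$ of a Banach lattice is a $K$-space if and only if
$Y^*$ has finite cotype.
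\end{corollary}

\begin{proof}
Only sufficiency needs proof. Let $J$ be the inclusion of $Y$ into the lattice.
By Maurey's theorem \cite[Theorem 11.14]{DJT95}, there is $q<\infty$ such that
every operator from a $C(Q)$-space into $Y^*$ is $q$-summing. Hence $J^*$ is a
$q$-concave operator, and $J$ is a $p$-convex operator
\cite[Section 1.d]{LT79}. Every $p$-convex operator factors through a
$p$-convex Banach lattice \cite{RT10}. Composing with the projection onto $Y$,
we get a $p$-convex lattice $L_0$ and operators $A:Y\to L_0$, $B:L_0\to Y$ with
$BA=\mathrm{id}_Y$. If $f$ is quasi-linear on $Y$, apply Theorem 5 to
$f\circ B$ and compose the resulting linear functional with $A$.
\end{proof}

\begin{example}
For $1<r<2$, the spaces $c_0(\ell^r)$, $\ell^\infty(\ell^r)$ and
$L^{r,\infty}[0,1]$ are $K$-spaces, since they are $p$-convex for $1<p<r$.
Neither of the two classical theorems applies to them. They contain $c_0$, so
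they have trivial type. Their duals do not have cotype $2$, so they are not
quotients of $\mathcal L_\infty$-spaces.
\end{example}

Corollary 2 and Theorem 5 are governed by finite cotype, whereas Theorem 2 is
governed by a strictly weaker condition. The space in Example 3 is neither
symmetric nor atomic, and we do not know the answer to the following question.

\medskip
\noindent{\bf Problem.} Is every symmetric function space, or every Banach
sequence space, without finite cotype localized?

\end{document}
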